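\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dimh}{\dim_{\mathrm H}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Besicovitch sets with sparse segments]{Improved bounds for Besicovitch
sets with sparse segments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove two estimates for sets which contain only part of a line in each
direction. First, if these parts have Hausdorff dimension at least $s$, where
$0<s<1$, then the set has Hausdorff dimension at least $ns+\eps_{n,s}$ in
$\R^n$, with $\eps_{n,s}>0$. Second, if each part consists of $K\ge 2$ points at
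mutual distances at least $\rho\geq\delta$, then one needs at least
$c_\eps\delta^\eps K^n(\rho/\delta)^{(n-1)/2}$ balls of radius $\delta$ to cover
the set. The second bound is sharp in all three parameters. Both results
strengthen what is given by the Kakeya maximal estimate, recently obtained in all
dimensions by OpenAI, and both use that estimate as an input.
\end{abstract}

\maketitle

\section{Introduction}

Fix an integer $n\geq 3$, and write $d=n-1$. We are concerned with the following
sets.

\begin{definition}
Let $0<s\leq 1$. A set $E\subset\R^n$ is an \emph{$s$-Furstenberg set} if for
every direction there is a line $\ell$ in that direction such that $E\cap\ell$
has Hausdorff dimension $\dimh(E\cap \ell)\geq s$. It is a \emph{Besicovitch set}
if $\ell$ can always be chosen so that $E\cap\ell$ contains a unit segment.
\end{definition}

\begin{definition}
For a bounded set $E$, let $N(E,\delta)$ be the least number of $\delta$-balls
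which cover $E$. The upper and lower \emph{Minkowski dimensions} of $E$ are the
upper and lower limits of $\log N(E,\delta)/\log(1/\delta)$ as $\delta\to0$. Both
are at least $\dimh E$.
\end{definition}

Wolff \cite{W1} proved that Besicovitch sets have dimension at least
$\frac{n+2}2$. For the upper Minkowski dimension this was raised to
$\frac{n+2}2+\eps_n$ by Katz, {\L}aba and Tao \cite{KLT} when $n=3$, and by
{\L}aba and Tao \cite{LT} when $n\geq4$. Later improvements include \cite{KT2},
\cite{KZ}, \cite{HRZ}, \cite{Za}. Wang and Zahl \cite{WZ} obtained the full
dimension when $n=3$. In October 2026 OpenAI \cite{OA} released a proof of the
local smoothing conjecture in every dimension; see \cite{XW} for an exposition.
This implies the Kakeya maximal estimate, so that Besicovitch sets have dimension
$n$ and, more generally,
\begin{equation}\label{old}
\dimh E\geq ns
\end{equation}
for every $s$-Furstenberg set $E$.

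The conclusion of the theorem of {\L}aba and Tao has thus reached its limit, as
far as dimension is concerned, and it is natural to weaken the hypothesis. One
may bend the segments, as Nadjimzadah \cite{Na} does. Here we thin them out
instead. The expected answer (see \cite{W2}, \cite{Zh}, \cite{WW}) is
\begin{equation}\label{conj}
\dimh E\geq ns+\frac{(n-1)(1-s)}2 .
\end{equation}
In the plane this is a theorem of Ren and Wang \cite{RW}, who built on work of
Orponen and Shmerkin \cite{OS}. In higher dimensions the bush argument gives
$s+\frac{n-1}2$, and Wang and Wu \cite{WW} have further estimates of hairbrush
type. For $n\ge4$ and $s$ close to $1$, we know of no bound better than
\eqref{old}. Our first result is that \eqref{old} is never sharp when $s<1$.

\begin{theorem}\label{main}
For all $n\geq3$ and $0<s<1$ there is an $\eps_{n,s}>0$ such that every
$s$-Furstenberg set $E\subset\R^n$ satisfies
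$$\dimh E\geq ns+\eps_{n,s}.$$
\end{theorem}

Our second result concerns covering numbers. It gives the optimal exponents.

\begin{theorem}\label{sep}
Let $n\geq3$, $0<\delta\leq\rho\leq1$, and let $K\geq2$ be an integer. Let
$E\subset[0,1)^n$, and suppose that for every direction there is a line in that
direction which contains $K$ points of $E$ at mutual distances at least $\rho$.
Then for every $\eps>0$
\begin{equation}\label{sep-bound}
N(E,\delta)\geq c_{n,\eps}\,\delta^{\eps}\,K^n
\Big(\frac\rho\delta\Big)^{\frac{n-1}2}.
\end{equation}
Conversely, whenever $K\rho\leq c_n$ there is such a set with
$N(E,\delta)\leq C_nK^n(\rho/\delta)^{\frac{n-1}2}$.
\end{theorem}

When $\rho=\delta$ and $K\sim1/\delta$, Theorem \ref{sep} says that Besicovitch
sets have Minkowski dimension $n$. A direct application of the maximal estimate,
at either of the scales $\delta$ and $\rho$, gives only the factor $K^n$; the
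gain is the last factor in \eqref{sep-bound}. When $K\sim1/\rho=\delta^{-s}$, the
exponent in \eqref{sep-bound} is exactly that of \eqref{conj}. So the discretized
form of \eqref{conj} holds in every dimension if the points are evenly spread
along each line. The closest earlier results of this kind known to us are those
of Guth, Solomon and Wang \cite{GSW}, who assume that the tubes rather than the
points are well spaced, in dimensions two and three.

We stress the limits of these results. Both theorems rest on the preprint
\cite{OA}, through Theorem \ref{maximal} below, and we give no new proof that
Besicovitch sets have full dimension. We do not prove \eqref{conj} in general,
and we do not compute $\eps_{n,s}$. Nor can we replace $\delta^\eps$ in
\eqref{sep-bound} by a power of $\log(1/\delta)$, as the conjecture discussed in
\cite{FS} would suggest.

The paper is arranged as follows. Sections \ref{notation} and \ref{inputs}
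contain notation and the results which we quote. In Section \ref{uniform} we pass
to a uniform family of lines and points. Such a family is described by two
functions: at scale $\delta^\alpha$, each line carries about
$\delta^{-\sigma(\alpha)}$ cubes, and there are about $\delta^{-P(\alpha)}$ cubes
in all. In Section \ref{three} we prove three general inequalities. Two come from
the Kakeya estimate. The third expresses the fact that two neighbouring points
determine a line, as in Sz\'ekely's proof \cite{Sz} of the Szemer\'edi--Trotter
theorem. Together they give Theorem \ref{sep} in Section \ref{sep-sec}.

For Theorem \ref{main} we follow the philosophy of \cite{KLT} and \cite{LT}, and
study a hypothetical family for which the known bound is an equality. This family
is produced in Section \ref{extremal}. The main step, in Section \ref{plany}, is
that it cannot be plany. If the lines through each small cube were nearly
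parallel to a hyperplane, we could fill the gaps in these lines at an
$(n-1)$-dimensional cost, whereas the Kakeya estimate says that the cost is
$n$-dimensional. In Section \ref{local} we use this transversality, and a
summation over scales in the manner of Hochman and Shmerkin \cite{HS}, to show
that $P=n\sigma$. In Section \ref{end} we see that this contradicts He's
extension \cite{He} of Bourgain's projection theorem \cite{Bo}. The use of
sum-product estimates to improve bounds for Furstenberg sets goes back to Katz
and Tao \cite{KT1}.

\section{Notation and preliminaries}\label{notation}

Constants may depend on $n$ and $s$. We write $X\lesssim Y$ if $X\leq CY$, and
$X\sim Y$ if $X\lesssim Y\lesssim X$. Lebesgue measure is denoted by $|\cdot|$
and cardinality by $\#$.

From Section \ref{uniform} on, $\delta=2^{-k}$ tends to zero along a sequence,
and most objects depend on $\delta$. We write $X\lessapprox Y$ if
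$X\leq\delta^{-o(1)}Y$, where the $o(1)$ is uniform over all lines, points and
cubes in question. We write $X\approx Y$ if $X\lessapprox Y\lessapprox X$.
Exponents such as $\alpha,\beta,\eta,u$ do not depend on $\delta$.

For $0\leq\alpha\leq1$, an \emph{$\alpha$-cube} is a half-open dyadic cube of
side $2^{-\lfloor\alpha k\rfloor}\sim\delta^\alpha$, and $Q_\alpha(x)$ is the
$\alpha$-cube containing $x$. Lines are oriented. We let $e(\ell)\in S^{n-1}$ be
the direction of $\ell$, and put $V_\beta(\ell)=Q_\beta(e(\ell))$. For a unit
vector $e$, the orthogonal projection onto $e^\perp$ is $\pi_e$.

\section{Maximal function and projection estimates}\label{inputs}

For $f$ on $\R^m$, let $f^*_\rho(e)$ be the supremum of the averages of $|f|$
over tubes of length $1$ and radius $\rho$ with direction $e$. Let
$f^{**}_\rho(x)$ be the same supremum over all such tubes containing $x$.

\begin{theorem}[\cite{OA}]\label{maximal}
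For all $m\geq2$, $\eps>0$ and $0<\rho\leq1$,
$$\|f^*_\rho\|_{L^m(S^{m-1})}+\|f^{**}_\rho\|_{L^m(\R^m)}
\leq C_{m,\eps}\,\rho^{-\eps}\|f\|_{L^m(\R^m)}.$$
\end{theorem}

These are the Kakeya and Nikodym maximal estimates. They are equivalent to each
other, and follow from local smoothing; see \cite{Ta}. We use them only in the
following form.

\begin{lemma}\label{count}
Let $F\subset\R^m$ be bounded, $m\geq2$, and let $\mathcal S$ be a family of
segments of length $O(1)$. Suppose that each $S\in\mathcal S$ contains $K(S)$
points of $F$ at mutual distances $\gtrsim\rho$.
\begin{itemize}
\item[(a)] If the directions of the segments are $\gtrsim\rho$ apart, then
$$N(F,\rho)\gtrsim_\eps\rho^{\eps}\rho^{m-1}\sum_{S}K(S)^m.$$
\item[(b)] If $K(S)\geq K\geq 1$ for all $S$, then, whatever the directions are,
$$N\Big(\bigcup_S S,\rho\Big)\lesssim_\eps\rho^{-\eps}(K\rho)^{-m}N(F,\rho).$$
\end{itemize}
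\end{lemma}

\begin{proof}
After a bounded rescaling the segments have length at most $1/2$. Let $f$ be the
characteristic function of the $2\rho$-neighbourhood of $F$, so that
$\|f\|_m^m\sim\rho^mN(F,\rho)$. We have $f^*_\rho\gtrsim K(S)\rho$ on a cap of
radius $c\rho$ about the direction of $S$, and $f^{**}_\rho\gtrsim K(S)\rho$ on
the $c\rho$-neighbourhood of $S$. Now apply Theorem \ref{maximal}.
\end{proof}

We also need the case of hyperplanes in \cite[Theorem 1]{He}.

\begin{theorem}[\cite{He}]\label{he}
For $0<b<n$ and $\kappa_0>0$ there is an $\eps>0$ such that the following holds
for all sufficiently small $\Delta$. Let $A$ be a subset of the unit ball of
$\R^n$ with $N(A,\Delta)\geq\Delta^{-b+\eps}$, and let $\nu$ be a probability
measure on $S^{n-1}$. Suppose that
\begin{align*}
N(A\cap B(x,\theta),\Delta)&\leq\Delta^{-\eps}\theta^{\kappa_0}N(A,\Delta),\\
\nu\{e:|e\cdot w|\leq\theta\}&\leq\Delta^{-\eps}\theta^{\kappa_0}
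\end{align*}
for all $\theta\geq\Delta$, $x\in\R^n$ and $w\in S^{n-1}$. Then for all $e$ in a
set of $\nu$-measure at least $1-\Delta^\eps$, and all $A'\subset A$ with
$N(A',\Delta)\geq\Delta^\eps N(A,\Delta)$, we have
$$N(\pi_eA',\Delta)\geq\Delta^{-\frac{n-1}nb-\eps}.$$
\end{theorem}

\section{The uniform reduction}\label{uniform}

\begin{definition}
A \emph{configuration} consists of the following data, for each $\delta$ in a
sequence tending to zero:
\begin{itemize}
\item a family $\LL$ of $\approx\delta^{-d}$ lines with $\delta$-separated
directions;
\item for each $\ell\in\LL$, a non-empty $\delta$-separated set
$Y(\ell)\subset\ell\cap[0,1)^n$, such that $\#Y(\ell)\approx\#Y(\ell')$ for all
$\ell,\ell'\in\LL$.
\end{itemize}
Its set of \emph{incidences} is $\Omega=\{(\ell,x):\ell\in\LL,\ x\in Y(\ell)\}$,
and its set of \emph{points} is $F=\bigcup_\ell Y(\ell)$.
\end{definition}

\begin{definition}
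For rational $\alpha,\beta\in[0,1]$, consider the maps which send
$(\ell,x)\in\Omega$ to
\begin{equation}\label{maps}
(\ell,Q_\alpha(x)),\qquad Q_\alpha(x),\qquad (Q_\alpha(x),V_\beta(\ell)).
\end{equation}
The configuration is \emph{uniform} if, for each of these maps, any two non-empty
fibres have $\approx$ the same cardinality, and if there are exponents
$\sigma(\alpha)$, $P(\alpha)$, $P(\alpha,\beta)$ such that the three maps take
$$\approx\delta^{-d-\sigma(\alpha)},\qquad\approx\delta^{-P(\alpha)},\qquad
\approx\delta^{-P(\alpha,\beta)}$$
values respectively.
\end{definition}

The next lemma is a standard piece of pigeonholing.

\begin{lemma}\label{unif}
Any configuration can be made uniform by passing to a subsequence and deleting
incidences, in such a way that $\#\LL$ and the cardinalities of the surviving
sets $Y(\ell)$ change only by factors $\approx1$.
\end{lemma}

\begin{proof}
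List the maps \eqref{maps} as $f_1,f_2,\dots$. For $\delta=2^{-k}$ put
$m=\lfloor\sqrt k\rfloor$ and $L=2+\log_2\#\Omega\lesssim k$, so that
$mL^m\approx1$. By pigeonholing, there are numbers $n_1,\dots,n_m$ and a set
$\Omega_1\subset\Omega$ with $\#\Omega_1\geq L^{-m}\#\Omega$, such that for
$i\le m$ each fibre of $f_i$ which meets $\Omega_1$ has between $n_i$ and $2n_i$
elements in $\Omega$. There are at most $\#\Omega/n_i$ such fibres.

As long as some fibre of some $f_i$, $i\le m$, meets the current set in a
positive number of elements smaller than $n_i/(2mL^m)$, delete those elements. In
all we delete at most $\frac12L^{-m}\#\Omega$ elements of $\Omega_1$. The
remaining set has cardinality $\approx\#\Omega$, and on it the non-empty fibres
of $f_i$ have cardinality $\approx n_i$. Since the map $(\ell,Q_0(x))$ records
just the line, the claims about $\LL$ and $Y(\ell)$ follow. A diagonal
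subsequence makes all the exponents converge.
\end{proof}

We shall use the following consequence of uniformity without comment. If $f$ and
$g$ are among the maps \eqref{maps} and $g$ is a function of $f$, then each value
of $g$ comes from $\approx\#f(\Omega)/\#g(\Omega)$ values of $f$. For instance,
if $\alpha<\alpha'$ and $Q$ is an $\alpha$-cube which meets $Y(\ell)$, then
$Y(\ell)\cap Q$ meets $\approx\delta^{-(\sigma(\alpha')-\sigma(\alpha))}$ of the
$\alpha'$-cubes.

The exponents are non-decreasing Lipschitz functions of $\alpha$ and $\beta$, and
we extend them to real arguments by continuity. We have
\begin{equation}\label{trivial}
\sigma(0)=P(0)=0,\qquad P(0,\beta)\leq d\beta,\qquad P(\alpha,\beta)\geq P(\alpha),
\end{equation}
and $\sigma$ has Lipschitz constant at most $1$. Also
$N(F,\delta)\approx\delta^{-P(1)}$.

\section{Three inequalities}\label{three}

In this section we fix an arbitrary uniform configuration. The Kakeya estimate
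can be applied at a coarse scale, or within a small cap of directions.

\begin{lemma}\label{kak}
For $0\leq\alpha\leq1$ we have
\begin{align}
P(\alpha)&\geq n\sigma(\alpha),\label{coarse}\\
P(1,1-\alpha)&\geq n\sigma(\alpha)+d(1-\alpha).\label{cap}
\end{align}
\end{lemma}

\begin{proof}
By continuity we may take $\alpha\in(0,1)$ rational. Put $\rho=\delta^\alpha$.
Each $Y(\ell)$ contains $\gtrapprox\delta^{-\sigma(\alpha)}$ points which are
$\rho$-separated. A cap of radius $\rho$ contains the directions of
$O((\rho/\delta)^d)$ lines of $\LL$, so we can select $\gtrapprox\rho^{-d}$ lines
with $\rho$-separated directions. Lemma \ref{count}(a) gives \eqref{coarse}.

Next let $\LL_V$ be the set of lines with a given value $V$ of $V_{1-\alpha}$,
and let $e_0$ be the direction of one of them. Apply the linear map which fixes
$e_0$ and dilates $e_0^\perp$ by $\rho/\delta$. The directions in $\LL_V$ lie
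within $O(\delta/\rho)$ of $e_0$ and are $\delta$-separated, so the new
directions are $\gtrsim\rho$ apart. Each $Y(\ell)$ is carried into a segment of
length $O(1)$, and no distance is decreased. Each $1$-cube is carried into a ball
of radius $O(\rho)$. By Lemma \ref{count}(a), the sets $Y(\ell)$ with
$\ell\in\LL_V$ together meet
$$\gtrapprox\rho^d\,\delta^{-n\sigma(\alpha)}\,\#\LL_V$$
of the $1$-cubes. Summing over $V$ gives \eqref{cap}.
\end{proof}

The third inequality bounds the number of directions through a cube by the number
of cubes near it. It applies just below a scale at which the sets $Y(\ell)$
divide.

\begin{definition}
A number $j\in(0,1)$ is a \emph{branching exponent} if $\sigma(\alpha)<\sigma(j)$
for all $\alpha<j$.
\end{definition}

\begin{lemma}\label{two}
If $j$ is a branching exponent and $0<\eta\leq1-j$, then
$$P(j+\eta,\eta)-P(j+\eta)\leq P(j+\eta)-P(j).$$
\end{lemma}

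\begin{proof}
We may take $\eta$ rational. There are rationals $\alpha<\alpha'<j$, as close to
$j$ as we please, with $\sigma(\alpha)<\sigma(\alpha')$. Put
$\gamma=\alpha'+\eta$.

Let $(\ell,x)\in\Omega$. The number of $\alpha'$-cubes which meet
$Y(\ell)\cap Q_\alpha(x)$ tends to infinity as $\delta\to0$. Hence this set
contains a point $x'$ with $|x-x'|\geq\delta^{\alpha'}$. The two cubes
$Q_\gamma(x)$ and $Q_\gamma(x')$ determine $\pm e(\ell)$ up to an error
$O(\delta^\eta)$, and so leave $O(1)$ possibilities for $V_\eta(\ell)$. Given
$Q_\gamma(x)$, there are $\lessapprox\delta^{-(P(\gamma)-P(\alpha))}$
possibilities for $Q_\gamma(x')$, since the two lie in the same $\alpha$-cube.
Thus
$$P(\gamma,\eta)-P(\gamma)\leq P(\gamma)-P(\alpha).$$
Now let $\alpha$ and $\alpha'$ tend to $j$.
\end{proof}

\section{The separated case}\label{sep-sec}

We now prove Theorem \ref{sep}, beginning with \eqref{sep-bound}. If this fails
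for some $\eps$, there is a sequence of examples along which the ratio of
$N(E,\delta)$ to $\delta^\eps K^n(\rho/\delta)^{d/2}$ tends to zero. Since
$K\lesssim1/\delta$, this forces $\delta\to0$. We may round $\delta$ down to a
power of two, and pass to a subsequence on which
$$\rho\approx\delta^r,\qquad K\approx\delta^{-t}$$
for some $0\le t\le r\le1$. It is then enough to show that
\begin{equation}\label{target}
N(E,\delta)\gtrapprox\delta^{-nt-d(1-r)/2}.
\end{equation}

If two points of a line are at least $\rho$ apart, then $\delta$-balls containing
them determine its direction up to sign and an error $O(\delta/\rho)$. Hence
$N(E,\delta)^2\gtrsim(\rho/\delta)^d$. This is \eqref{target} when $t=0$.

Suppose that $t>0$. Take a maximal $\delta$-separated set of directions, and for
each of them a line and $K$ points as in the hypothesis. This is a configuration,
which we make uniform by Lemma \ref{unif}. Then $\sigma(1)=t$. If $\alpha>r$ and
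$\delta$ is small, an $\alpha$-cube contains at most one point of each $Y(\ell)$,
so $\sigma(\alpha)=t$. By continuity $\sigma(r)=t$.

Let $j$ be the least number with $\sigma(j)=t$, so that $0<j\leq r$. If $j=1$,
then \eqref{target} follows from \eqref{coarse}. Otherwise $j$ is a branching
exponent. Lemma \ref{two} with $\eta=1-j$, followed by Lemma \ref{kak}, gives
$$2P(1)\geq P(j)+P(1,1-j)\geq 2nt+d(1-j)\geq2nt+d(1-r).$$
This proves \eqref{target}.

For the converse we adapt Wolff's lattice example \cite{W2}. Let $C_0$ be a large
constant and put
$$\Delta=\frac{\delta}{C_0K\rho},\qquad L=\lceil\Delta^{-1/2}\rceil.$$
For a suitable integer $H\sim\sqrt K$ we can choose $K$ distinct fractions $p/q$
with $H\leq p,q\leq2H$. To each we attach the height $h\in(0,1)$ defined by
$\sqrt2\,h/(1-h)=p/q$. These heights are $\gtrsim1/K$ apart. Let $G$ be the set of
all points
$$\Big(\frac{(1-h)z}{qL},\,h\Big),\qquad z\in\Z^d,\quad|z|\leq CHL,$$
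as $p/q$ runs over the chosen fractions. Then $G$ has diameter $O(1)$ and
$$\#G\lesssim K(HL)^d\sim K(K/\Delta)^{d/2}.$$

Let $v\in[-1,1]^d$. As $\sqrt2$ is badly approximable, its first $L$ multiples
are $O(1/L)$-dense modulo $1$. So there are $a,b\in\Z^d$ of size $O(L)$ with
$|\sqrt2\,b-a-Lv|\lesssim1/L$. At each of our heights,
$$\frac aL+hv=\frac{(1-h)a+\sqrt2\,hb}{L}+O(\Delta)
=\frac{(1-h)(qa+pb)}{qL}+O(\Delta).$$
Thus the $C\Delta$-neighbourhood of $G$ contains $K$ points, $\gtrsim1/K$ apart,
on a line parallel to $(v,1)$. The union of $n$ copies of this neighbourhood,
with the coordinates permuted, does the same for every direction. Dilate the
union by $C_0K\rho$. The points on each line become $\rho$-separated, and the
resulting set $E$ satisfies
$$N(E,\delta)\lesssim K(K/\Delta)^{d/2}\sim K^n(\rho/\delta)^{d/2}.$$
If $K\rho\leq c_n$, a translate of $E$ lies in $[0,1)^n$. Theorem \ref{sep} is
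proved.

\section{The extremal reduction}\label{extremal}

The rest of the paper proves Theorem \ref{main}. Fix $0<s<1$, and suppose that
the theorem is false for this $s$.

\begin{proposition}\label{ext}
There is a uniform configuration such that
\begin{equation}\label{ext-eq}
\sigma(\alpha)\geq s\alpha\ \hbox{ for }0\leq\alpha\leq1,\qquad\sigma(1)=s,
\qquad P(1)=ns.
\end{equation}
\end{proposition}

\begin{proof}
Let $0<\eps<s$, and take an $s$-Furstenberg set $E$ with $\dimh E<ns+\eps$. Let
$\ell_e$ be its line in direction $e$, and let $\mathcal H$ denote
$(s-\eps)$-dimensional Hausdorff content. After a translation, countable
subadditivity gives a $c_0>0$ and a set $\Theta\subset S^{n-1}$ of outer measure
at least $c_0$, such that $\mathcal H(E\cap\ell_e\cap[0,1)^n)\geq c_0$ for all
$e\in\Theta$.

Choose $k_0\geq1/\eps$ with $\sum_{k\geq k_0}k^{-2}<c_0$. Cover $E\cap[0,1)^n$ by
dyadic subcubes of $[0,1)^n$ whose sides $r_i\leq2^{-k_0}$ satisfy
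$\sum r_i^{ns+\eps}\leq1$. Let $E_k$ be the union of the cubes of side $2^{-k}$.
For each $e\in\Theta$ there is a $k\geq k_0$ with
\begin{equation}\label{content}
\mathcal H(E_k\cap\ell_e)\geq k^{-2}.
\end{equation}
Hence for some $k\geq k_0$, \eqref{content} holds on a set of directions of outer
measure at least $k^{-2}$. Put $\delta=2^{-k}$, and let $\LL$ consist of
$\gtrsim k^{-2}\delta^{-d}$ of the corresponding lines, with $\delta$-separated
directions.

By the discrete Frostman lemma \cite[Lemma 3.13]{FO}, \eqref{content} implies
that $E_k\cap\ell$ has a $\delta$-separated subset $Y(\ell)$ of cardinality
$\gtrsim k^{-2}\delta^{-s+\eps}$, with $O((r/\delta)^{s-\eps})$ points in any ball
of radius $r\geq\delta$. Also $N(E_k,\delta)\lesssim\delta^{-ns-\eps}$.

Letting $\eps\to0$ we obtain a configuration, to which we apply Lemma \ref{unif}.
Each $Y(\ell)$ now has $\approx\delta^{-s}$ points, of which
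$\lessapprox\delta^{-s(1-\alpha)}$ lie in any $\alpha$-cube. This gives the
claims about $\sigma$. Finally $P(1)\leq ns$ by construction, and $P(1)\geq ns$
by \eqref{coarse}.
\end{proof}

From now on we fix this configuration, and put
$$\kappa=\frac{1-s}n.$$

\section{Absence of planiness}\label{plany}

We first describe the idea. Inside a cube of side $\delta^{1-u}$, each $Y(\ell)$
occupies a proportion $\lambda\lessapprox\delta^{(1-s)u}$ of its line. Suppose
that we fill in the missing parts. Because the Kakeya estimate was an equality
before filling, it forces the set to grow by a factor $\lambda^{-n}$. But if the
lines in each cube are parallel to a hyperplane, the filling takes place
separately in parallel slabs, and the Nikodym estimate in $\R^{n-1}$ limits the
growth to $\lambda^{-(n-1)}$. Making this quantitative shows that only a small
fraction of the lines can be so placed.

\begin{proposition}\label{broad}
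Let $u\in(0,1]$ be rational, and choose a unit vector $w_Q$ for each
$(1-u)$-cube $Q$. Let $p$ be the proportion of incidences $(\ell,x)\in\Omega$ for
which
$$|e(\ell)\cdot w_Q|\leq\delta^u,\qquad\hbox{where }Q=Q_{1-u}(x).$$
Then $p\lessapprox\delta^{\kappa u}$.
\end{proposition}

\begin{proof}
By \eqref{ext-eq}, the number
$$g=u-\big(\sigma(1)-\sigma(1-u)\big)$$
satisfies $g\geq(1-s)u$. Call a pair $(\ell,Q)$ \emph{flat} if $Q$ is a
$(1-u)$-cube which meets $Y(\ell)$ and $|e(\ell)\cdot w_Q|\leq\delta^u$. Let
$m(\ell)$ be the number of flat pairs with first entry $\ell$. By uniformity,
$$\sum_\ell m(\ell)\approx p\,\delta^{-d-\sigma(1-u)}.$$
For each flat pair choose a segment $S(\ell,Q)\subset\ell$ of length
$\sim\delta^{1-u}$ which contains $\ell\cap Q$. Let $F'$ be the union of these
segments. We estimate $N(F',\delta)$ in two ways.

The segments on a given line have bounded overlap, so $F'\cap\ell$ contains
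$\gtrsim m(\ell)\delta^{-u}$ points which are $\delta$-separated. We apply Lemma
\ref{count}(a), and then H\"older's inequality with $\#\LL\lesssim\delta^{-d}$, to
get
\begin{equation}\label{lower}
N(F',\delta)\gtrapprox\delta^d\sum_\ell\big(m(\ell)\delta^{-u}\big)^n
\gtrsim\Big(\delta^{d-u}\sum_\ell m(\ell)\Big)^n
\approx p^n\delta^{-n(s+g)}.
\end{equation}

For the upper bound, fix $Q$ and an integer $i$. Consider the flat pairs
$(\ell,Q)$ for which the midpoint $y$ of $S(\ell,Q)$ satisfies
$i\delta\leq y\cdot w_Q<(i+1)\delta$. Let $F'_{Q,i}$ be the union of their
segments, and $F_{Q,i}$ the union of their sets $Y(\ell)\cap Q$. By flatness,
both sets lie in the slab where $y\cdot w_Q=i\delta+O(\delta)$. The projection
$\pi_{w_Q}$ therefore changes their $\delta$-covering numbers by bounded factors.
It also changes distances along each of these segments by a factor $\sim1$.

Project by $\pi_{w_Q}$ and dilate by $\delta^{u-1}$. We obtain segments of length
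$\sim1$ in $\R^{n-1}$. Each contains
$\gtrapprox\delta^{-(\sigma(1)-\sigma(1-u))}=\delta^{g-u}$ points of the image of
$F_{Q,i}$, at mutual distances $\gtrsim\delta^u$. Lemma \ref{count}(b), with
$m=n-1$ and $\rho=\delta^u$, gives
$$N(F'_{Q,i},\delta)\lessapprox\delta^{-(n-1)g}N(F_{Q,i},\delta).$$
Each $1$-cube meets $O(1)$ of the sets $F_{Q,i}\subset F$. Summing over $Q$ and
$i$, and using $P(1)=ns$, we obtain
$$N(F',\delta)\lessapprox\delta^{-(n-1)g-ns}.$$
Comparison with \eqref{lower} gives
$p^n\lessapprox\delta^g\leq\delta^{n\kappa u}$.
\end{proof}

For a dyadic cube $Q$ which meets $F$, let $\nu_Q$ be the distribution of
$e(\ell)$ when $(\ell,x)$ is drawn uniformly from the incidences with $x\in Q$.

\begin{corollary}\label{good}
Let $\alpha\in[0,1)$ be rational, and let $U$ be a finite set of rationals in
$(0,1-\alpha]$. For each $\delta$ there is an $\alpha$-cube $Q$ meeting $F$ such
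that
\begin{equation}\label{frost}
\sup_{w\in S^{n-1}}\nu_Q\{e:|e\cdot w|\leq\delta^u\}\lessapprox\delta^{\kappa u}
\qquad\hbox{for all }u\in U.
\end{equation}
Moreover, for all real $\alpha,\eta\geq0$ with $\alpha+\eta\leq1$,
\begin{equation}\label{many}
P(\alpha,\eta)-P(\alpha)\geq\kappa\eta.
\end{equation}
\end{corollary}

\begin{proof}
Fix $u\in U$. For each $\alpha$-cube take a vector $w$ which attains the supremum
in \eqref{frost}, and assign it to all the $(1-u)$-cubes inside. By Proposition
\ref{broad}, the average of the supremum over all $\alpha$-cubes, weighted by
their numbers of incidences, is $\lessapprox\delta^{\kappa u}$. Since $U$ is
finite, Markov's inequality gives one cube which works for all $u\in U$.

For \eqref{many} we may take $\alpha$ and $\eta>0$ rational. Let $u\in(0,\eta)$
be rational, and choose $Q$ as above for $U=\{u\}$. For small $\delta$, the unit
vectors in any $\eta$-cube lie in a set of the form
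$\{|e\cdot w|\leq\delta^u\}$. So the support of $\nu_Q$ meets
$\gtrapprox\delta^{-\kappa u}$ of the $\eta$-cubes. By uniformity it meets
$\approx\delta^{-(P(\alpha,\eta)-P(\alpha))}$ of them. Now let $u\to\eta$.
\end{proof}

\section{Local structure}\label{local}

Let $\alpha\geq0$ and $\eta>0$ be rationals with $\alpha+\eta\leq1$, and put
$\Delta=\delta^\eta$. We look inside one $\alpha$-cube $Q$ meeting $F$, at
relative resolution $\Delta$. It will turn out that, for most $\alpha$, each
direction present in $Q$ occurs at a substantial part of the points of $Q$.

Rescale $Q$ to a cube of unit diameter centred at the origin. Let $A$ be the set
of rescaled centres of the $(\alpha+\eta)$-cubes which meet $F\cap Q$. Its points
are $\gtrsim\Delta$ apart, and
\begin{equation}\label{sizeA}
\#A\approx\delta^{-(P(\alpha+\eta)-P(\alpha))}.
\end{equation}
For $e$ in the support of $\nu_Q$, let $A_e\subset A$ correspond to the cubes
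$Q_{\alpha+\eta}(x)$, where $(\ell,x)$ ranges over the incidences with $x\in Q$
and $V_\eta(\ell)=Q_\eta(e)$. By uniformity,
\begin{equation}\label{sizeAe}
\#A_e\approx\delta^{\zeta}\,\#A,
\end{equation}
where
$$\zeta=\zeta(\alpha,\eta)=\big(P(\alpha,\eta)-P(\alpha)\big)
-\big(P(\alpha+\eta,\eta)-P(\alpha+\eta)\big).$$
In particular $\zeta\geq0$. These numbers telescope, so that by \eqref{trivial}
\begin{equation}\label{tele}
\sum_{i=0}^{M-1}\zeta\Big(\frac iM,\frac1M\Big)\leq\frac dM
\end{equation}
for every positive integer $M$.

Suppose that $y\in A_e$ comes from the incidence $(\ell,x)$. Then $Y(\ell)\cap Q$
supplies $\approx\delta^{-(\sigma(\alpha+\eta)-\sigma(\alpha))}$ points of $A$.
All of them lie within $O(\Delta)$ of the line through $y$ with direction $e$.
Taking a maximal $C\Delta$-separated subset of $\pi_eA_e$, we conclude that
\begin{equation}\label{proj}
N(\pi_eA_e,\Delta)\lessapprox\delta^{\sigma(\alpha+\eta)-\sigma(\alpha)}\,\#A.
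\end{equation}

\begin{lemma}\label{incr}
We have
$$P(\alpha+\eta)-P(\alpha)\geq n\big(\sigma(\alpha+\eta)-\sigma(\alpha)\big)
-\frac{2n^2}{\kappa}\,\zeta(\alpha,\eta).$$
\end{lemma}

\begin{proof}
If $n\zeta/\kappa\geq\eta$ the right-hand side is not positive, and there is
nothing to prove. Otherwise take a rational $u$ with $n\zeta/\kappa<u\leq\eta$,
and choose $Q$ by Corollary \ref{good} with $U=\{u\}$.

Let $e_1,\dots,e_n$ be independent with law $\nu_Q$, and put
$A'=\bigcap_iA_{e_i}$. By Jensen's inequality and \eqref{sizeAe},
$$\mathbf E\,\#A'=\sum_{y\in A}\big(\nu_Q\{e:y\in A_e\}\big)^n
\gtrapprox\delta^{n\zeta}\,\#A.$$
By \eqref{frost}, the probability that some $e_i$ lies within $\delta^u$ of the
span of its predecessors is $\lessapprox\delta^{\kappa u}$. As
$\kappa u>n\zeta$, this event makes a negligible contribution to the
expectation. We can therefore fix $e_1,\dots,e_n$ with
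$$|\det(e_1,\dots,e_n)|\geq\delta^{(n-1)u},\qquad
\#A'\gtrapprox\delta^{n\zeta}\,\#A.$$

After a linear change of variables, the Loomis--Whitney inequality reads
$$|\det(e_1,\dots,e_n)|\,|W|^{n-1}\leq\prod_{i=1}^n|\pi_{e_i}W|$$
for open sets $W\subset\R^n$. Let $W$ be the $\Delta$-neighbourhood of $A'$. The
powers of $\Delta$ cancel, and \eqref{proj} gives
$$\delta^{(n-1)u}\big(\delta^{n\zeta}\#A\big)^{n-1}\lessapprox
\big(\delta^{\sigma(\alpha+\eta)-\sigma(\alpha)}\#A\big)^n.$$
By \eqref{sizeA}, this means that
$$P(\alpha+\eta)-P(\alpha)\geq n\big(\sigma(\alpha+\eta)-\sigma(\alpha)\big)
-n(n-1)\zeta-(n-1)u.$$
Now let $u$ decrease to $n\zeta/\kappa$.
\end{proof}

It follows that equality at the finest scale forces equality at every scale.

\begin{proposition}\label{equal}
We have $P(\alpha)=n\sigma(\alpha)$ for all $0\leq\alpha\leq1$.
\end{proposition}

\begin{proof}
Let $\alpha_1<\alpha_2$ be rationals in $[0,1]$, and let $M$ be a multiple of
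their denominators. Sum Lemma \ref{incr} over the intervals
$[\frac iM,\frac{i+1}M]$ contained in $[\alpha_1,\alpha_2]$. By \eqref{tele} the
total error is $O(1/M)$. Letting $M\to\infty$, we find that the continuous
function $P-n\sigma$ is non-decreasing. It vanishes at $0$ by \eqref{trivial},
and at $1$ by \eqref{ext-eq}.
\end{proof}

\section{Conclusion of the proof}\label{end}

We shall apply Theorem \ref{he} on a range of scales where $\sigma$ is nearly
linear, with slope strictly between $0$ and $1$. We must first rule out the
possibility that the slope takes only the values $0$ and $1$.

\begin{lemma}\label{slope}
The set of $\alpha\in(0,1)$ with $0<\sigma'(\alpha)<1$ has positive measure.
\end{lemma}

\begin{proof}
Since $\int_0^1\sigma'=s<1$, it is enough to show that $\sigma'$ never vanishes.
Suppose that $\sigma'(\alpha_0)=0$ with $0<\alpha_0<1$, and let $j$ be the least
number with $\sigma(j)=\sigma(\alpha_0)$. We have $j>0$, because
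$\sigma(\alpha_0)\geq s\alpha_0>0$. Thus $j$ is a branching exponent. Either
$j=\alpha_0$, or $\sigma$ is constant on $[j,\alpha_0]$. In both cases the right
derivative of $\sigma$ at $j$ is zero.

On the other hand, if $j+2\eta\leq1$, then \eqref{many}, Lemma \ref{two} and
Proposition \ref{equal} give
$$\kappa\eta\leq P(j+\eta,\eta)-P(j+\eta)\leq P(j+\eta)-P(j)
=n\big(\sigma(j+\eta)-\sigma(j)\big).$$
This is a contradiction for small $\eta$.
\end{proof}

By Lemma \ref{slope} there is an $a\in(0,1)$ such that
$\{\alpha:|\sigma'(\alpha)-a|<\tau\}$ has positive measure for every $\tau>0$. Let
$\eps$ be given by Theorem \ref{he} with
$$b=na,\qquad\kappa_0=\min(\kappa,na),$$
and put $\tau=\eps/(10n)$.

We next choose the range of scales. Let $G_M$ be the set of $\alpha_0\in(0,1)$
such that
$$|\sigma(\beta)-\sigma(\alpha_0)-a(\beta-\alpha_0)|\leq\tau|\beta-\alpha_0|$$
for all $\beta\in[0,1]$ with $|\beta-\alpha_0|\leq1/M$. These sets increase with
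$M$, and their union contains every point at which $|\sigma'-a|<\tau$. So there
is a $c_1>0$ such that $|G_M|\geq c_1$ for all large $M$. Then $G_M$ meets at
least $c_1M$ of the intervals $[\frac iM,\frac{i+1}M]$. By \eqref{tele}, one of
these has $\zeta\leq d/(c_1M^2)$. Taking $M$ large, we obtain rationals $\alpha$
and $\eta=1/M$ such that
\begin{equation}\label{window}
\zeta(\alpha,\eta)\leq\tau\eta,\qquad
|\sigma(\alpha+u)-\sigma(\alpha)-au|\leq2\tau\eta\quad\hbox{for }0\leq u\leq\eta.
\end{equation}

Fix an integer $J\geq1/\tau$, and choose the $\alpha$-cube $Q$ by Corollary
\ref{good} with $U=\{\eta/J,2\eta/J,\dots,\eta\}$. Let $\Delta=\delta^\eta$, $A$
and $A_e$ be as in Section \ref{local}. We check the hypotheses of Theorem
\ref{he} for $A$ and $\nu_Q$.

By \eqref{sizeA}, \eqref{window} and Proposition \ref{equal},
$$\Delta^{-na+2n\tau}\lessapprox\#A\lessapprox\Delta^{-na-2n\tau}.$$
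For $u\in U$, the proportion of $A$ which comes from a single $(\alpha+u)$-cube
is
$$\lessapprox\delta^{P(\alpha+u)-P(\alpha)}\leq\Delta^{-2n\tau}(\delta^u)^{na}.$$
Any $\theta\in[\Delta,1]$ satisfies
$\theta\leq\delta^u\leq\Delta^{-\tau}\theta$ for some $u\in U\cup\{0\}$. Since
$\kappa_0\leq1$, the last estimate and \eqref{frost} give
\begin{align*}
N(A\cap B(x,\theta),\Delta)&\lessapprox\Delta^{-(2n+1)\tau}\theta^{\kappa_0}
N(A,\Delta),\\
\nu_Q\{e:|e\cdot w|\leq\theta\}&\lessapprox\Delta^{-\tau}\theta^{\kappa_0}
\end{align*}
for all $x$ and $w$. These bounds are trivial for $\theta>1$. As
$(2n+1)\tau<\eps$, the hypotheses hold once $\delta$ is small.

By \eqref{sizeAe} and \eqref{window}, every $e$ in the support of $\nu_Q$
satisfies $N(A_e,\Delta)\gtrapprox\Delta^\tau N(A,\Delta)$. Theorem \ref{he}
therefore provides such an $e$ with
$$N(\pi_eA_e,\Delta)\geq\Delta^{-(n-1)a-\eps}.$$
However, \eqref{proj}, \eqref{sizeA}, Proposition \ref{equal} and \eqref{window}
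give
$$N(\pi_eA_e,\Delta)\lessapprox\delta^{-(n-1)(\sigma(\alpha+\eta)-\sigma(\alpha))}
\leq\Delta^{-(n-1)a-2n\tau}.$$
Since $2n\tau<\eps$, the two estimates are incompatible as $\delta\to0$. This
proves Theorem \ref{main}. \qed

\end{document}
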